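\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist{nosep,leftmargin=2em}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\p}{\mathfrak p}
\renewcommand{\o}{\mathfrak o}
\newcommand{\bs}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
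\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Parahoric test vectors for Gan--Gross--Prasad periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=U_n\times U_{n+1}$ be a product of unitary or orthogonal groups over a nonarchimedean local field, let $H$ be the diagonal copy of $U_n$, and let $K\subset G$ be the compact subgroup attached to a vertex lattice of any type. We prove that if an irreducible representation $\pi$ of $G$ has a nonzero $K$-fixed vector, then every nonzero $H$-invariant functional on $\pi$ is nonzero on $\pi^K$. The representation need not be tempered or generic. We also prove an analogue at Iwahori level. As an application, we determine when the local relative character of a vertex parahoric subgroup vanishes, and settle the case left open by Liu and Zhang in a conjecture of Disegni and Zhang.
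\end{abstract}

\maketitle

\section{Introduction}

Fix a nonarchimedean local field $F_0$. Let $F$ be either $F_0$ or a separable quadratic extension of it, with involution $x\mapsto\bar x$, ring of integers $\o$, maximal ideal $\p=\varpi\o$, residue field $\BF_q$ and normalized valuation $\val$. We require $q$ to be odd unless $F/F_0$ is unramified of degree two. Thus we may fix $\theta\in\o$ with $\theta+\bar\theta=1$.

Consider nondegenerate hermitian spaces (quadratic spaces if $F=F_0$) of dimensions $n$ and $n+1$,
\[
V_n\subset V_{n+1}=V_n\oplus Fu,\qquad u\perp V_n,\qquad \ip uu=1.
\]
The last condition can always be arranged by rescaling the form, which we take to be linear in the first variable. Let $U_r$ be the full isometry group of $V_r$. Put $G:=U_n\times U_{n+1}$, and let $H\subset G$ be the diagonal copy of $U_n$. For an irreducible smooth complex representation $\pi=\pi_n\otimes\pi_{n+1}$ of $G$, the space $\Hom_H(\pi,\C)$ is the subject of the local Gan--Gross--Prasad conjecture \cite{GGP}. In characteristic zero it has dimension at most one \cite{AGRS}. The test vector problem, which goes back to Gross and Prasad \cite{GP}, asks for a natural subspace of $\pi$ on which a nonzero $\ell\in\Hom_H(\pi,\C)$ does not vanish.

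A lattice $\Lambda\subset V_r$ is a \emph{vertex lattice} if $\Lambda\subset\Lambda^\vee\subset\varpi^{-1}\Lambda$. Its \emph{type} is $t(\Lambda):=\dim_{\BF_q}\Lambda^\vee/\Lambda$. For a vertex lattice $\Lambda\subset V_n$, define
\[
K_n:=\operatorname{Stab}_{U_n}(\Lambda),\qquad
K_{n+1}:=\operatorname{Stab}_{U_{n+1}}(\Lambda\oplus\o u),\qquad
K(\Lambda):=K_n\times K_{n+1}.
\]
When $F/F_0$ is unramified quadratic, these are the vertex parahoric subgroups. They are the levels at which Z.~Zhang \cite{Z} proved arithmetic transfer. To use such a level in the $p$-adic arithmetic Gan--Gross--Prasad formula of Disegni and W.~Zhang \cite{DZ}, one has to know that $\pi^{K(\Lambda)}$ contains a test vector.

This has been established in special cases. For self-dual $\Lambda$, it follows from the theory of Whittaker--Shintani functions \cite{KMS,Kh}. For unramified unitary groups and tempered $\pi$, Dang \cite{D} treats the case where $\pi_n$ is unramified and $\pi_{n+1}$ has a newform. Liu and L.~Zhang \cite{LZ} treat the case where both base changes have conductor one, and there $t(\Lambda)=1$. These two papers transfer the question to general linear groups and evaluate a Rankin--Selberg integral; see \cite{Ka} for further such evaluations at parahoric level. For general $\Lambda$, the space $\pi^{K(\Lambda)}$ can be large and its Hecke algebra is noncommutative.

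We solve the problem for all types and all representations. Write $\mathsf H(U_r,K_r)$ for the Hecke algebra of compactly supported $K_r$-biinvariant functions on $U_r$.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset V_n$ be any vertex lattice and let $K=K(\Lambda)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The space $C_c(K_n\bs U_{n+1}/K_{n+1})$ is spanned by the convolutions $\phi*\phi'$ with $\phi\in\mathsf H(U_n,K_n)$ and $\phi'\in\mathsf H(U_{n+1},K_{n+1})$. Equivalently, $\mathbf 1_{HK}$ generates the Hecke module $C_c^\infty(H\bs G)^K$.
\item Let $\pi$ be an irreducible smooth representation of $G$ with $\pi^K\neq0$. Then
\[
\ell|_{\pi^K}\neq0\qquad\text{for every nonzero }\ell\in\Hom_H(\pi,\C).
\]
\end{enumerate}
\end{theorem}

For a chain $\Lambda_\bullet=(\Lambda_1\subset\cdots\subset\Lambda_s)$ of vertex lattices in $V_n$, with repetitions allowed, put $K(\Lambda_\bullet):=\bigcap_iK(\Lambda_i)$. In the next theorem, the levels of $\pi_n$ and $\pi_{n+1}$ are not assumed to be related.

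\begin{theorem}\label{thm:chain}
Let $\pi$ be irreducible and let $\ell\in\Hom_H(\pi,\C)$ be nonzero. Suppose that, for $r=n,n+1$, the stabilizer of some chain of $s$ vertex lattices in $V_r$ fixes a nonzero vector of $\pi_r$. Then $\ell$ is nonzero on $\pi^{K(\Lambda_\bullet)}$ for some chain $\Lambda_\bullet$ of $s$ vertex lattices in $V_n$.

In particular, if $F/F_0$ is unramified quadratic and $\pi$ is Iwahori-spherical, then $\ell$ is nonzero on $\pi^{K(\Lambda_\bullet)}$ for every maximal chain $\Lambda_\bullet$.
\end{theorem}

Our application concerns the local relative character $J_\pi$ and the idempotent $e_K$ attached to $K$. The definitions are recalled in \S\ref{sec:char}.

\begin{corollary}\label{cor}
Let $F/F_0$ be unramified quadratic of characteristic zero, with $q$ odd. Let $\pi$ be irreducible and tempered, with $\Hom_H(\pi,\C)\neq0$.
\begin{enumerate}[label=\textup{(\alph*)}]
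\item For every vertex parahoric subgroup $K$, we have $J_\pi(e_K)\neq0$ if and only if $\pi^K\neq0$.
\item Suppose that the base change of $\pi_n$ has conductor one, that the base change of $\pi_{n+1}$ is unramified, and that both have trivial central character. Then $J_\pi(e_{K(\Lambda)})\neq0$ for some $\Lambda$ of type $1$ or $n-1$.
\end{enumerate}
\end{corollary}

Part (b) is the case that \cite[Remark 5.2]{LZ} identifies as remaining in \cite[Conjecture 3.6.10]{DZ}.

Our proof computes no period. We filter the Hecke module by a distance on the building, and show that the leading terms are governed by a Hall bimodule of a cyclic quiver. For the quiver with one vertex, this is the mirabolic Hall bimodule of Finkelberg, Ginzburg and Travkin \cite{FGT}, who also found generators for the mirabolic Hecke bimodules of $\GL_N$. An argument by leading terms suffices for Theorem \ref{thm:chain}, but it does not control the type of the lattices that appear. The main new step, Theorem \ref{thm:zero}, supplies this control. We prove it by a Fourier transform to the Kronecker quiver, where it reduces to two linear recurrences.

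In \S\ref{sec:prelim} we describe the relative positions of lattices. The Hall bimodule is studied in \S\ref{sec:hall} and its part of defect zero in \S\ref{sec:zero}, which ends with the proofs of the two theorems. Corollary \ref{cor} is deduced in \S\ref{sec:char}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattice sequences}
Fix $s\geq1$ and put $m:=2s$. A \emph{lattice sequence} in an $F$-vector space is a family of lattices $a=(a_i)_{i\in\Z}$ with $a_{i+1}\subset a_i$ and $a_{i+m}=\varpi a_i$. Sums, intersections and inclusions of sequences are taken termwise. We write $a(v):=\sup\{i:v\in a_i\}$. In a hermitian space, the dual sequence is
\[
a_i^*:=\{v:\ip v{a_{1-i}}\subset\p\}.
\]
If $a$ is self-dual, then
\begin{equation}\label{ineq}
m\val\ip vw\geq a(v)+a(w).
\end{equation}
Moreover $a_0\subset a_{-1}\subset\cdots\subset a_{1-s}$ is then a chain of vertex lattices, and every chain of $s$ vertex lattices comes from a unique self-dual sequence.

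Let $X$ be the set of self-dual sequences in $V_{n+1}$, and put
\[
Y:=\{a\in X:u\in a_0\}.
\]
For $a\in Y$, \eqref{ineq} gives $a_i=(a_i\cap V_n)\oplus\p^{\lceil i/m\rceil}u$. Hence $Y$ is identified with the set of chains $\Lambda_\bullet$ of $s$ vertex lattices in $V_n$. The product of the stabilizers of $a$ in $U_n$ and in $U_{n+1}$ is $K(\Lambda_\bullet)$.

The following lemma says that two points of the building lie in an apartment (see \cite{BT}). We include a proof that covers all our cases at once.

\begin{lemma}\label{lem:apt}
Let $a,b$ be self-dual sequences in a hermitian space $V$. There are mutually orthogonal hyperbolic pairs $(e_j,f_j)$, with orthogonal complement $V^0$, such that the decomposition $V=V^0\oplus\bigoplus_j(Fe_j\oplus Ff_j)$ splits both $a$ and $b$, the two sequences agree on $V^0$, and
\[
a(e_j)=-a(f_j)>b(e_j)=-b(f_j).
\]
If $a_i/a_{i+1}$ and $b_i/b_{i+1}$ have the same length for all $i$, then $a$ and $b$ are conjugate under the isometry group of $V$.
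\end{lemma}

\begin{proof}
For $v\neq0$, self-duality provides $v'$ with $\ip v{v'}=1$ and $b(v')=-b(v)$. By \eqref{ineq} we have $a(v')\leq-a(v)$. By this and the symmetric statement, the functions $a-b$ and $b-a$ on $V\setminus\{0\}$ have the same maximum. If $a\neq b$, this maximum is positive. Choose $v$ at which $a-b$ attains it, so that $a(v')=-a(v)$.

By \eqref{ineq}, we have $m\val\ip vv\geq2a(v)$ and $m\val\ip{v'}{v'}\geq-2b(v)$. Hence $\ip vv\ip{v'}{v'}\in\p$. Hensel's lemma gives $\mu\in F_0\cap\ip vv\o$ such that $v+\theta\mu v'$ is isotropic. Let $e$ be the unit multiple of this vector with $\ip e{v'}=1$, and put $f:=v'-\theta\ip{v'}{v'}e$. Then $(e,f)$ is a hyperbolic pair. The same estimates give $c(e)\geq c(v)$ and $c(f)\geq-c(v)$ for $c=a,b$, and these are equalities by \eqref{ineq}. Therefore the projections $x\mapsto\ip xfe$ and $x\mapsto\ip xef$ preserve $a$ and $b$. We split off the plane $Fe\oplus Ff$ and proceed by induction.

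The hypothesis of the last assertion says that the multisets $\{\pm a(e_j)\}$ and $\{\pm b(e_j)\}$ agree in $\Z/m$. We then pass from $a$ to $b$ by permuting the planes, by swaps $e_j\leftrightarrow f_j$, and by maps $(e_j,f_j)\mapsto(\lambda e_j,\bar\lambda^{-1}f_j)$.
\end{proof}

\subsection{Relative position}
Let $\CC$ be the category of families $N=(N_i)_{i\in\Z/m}$ of $\o$-modules of finite length, with maps $\tau:N_{i+1}\to N_i$ such that $\tau^m=\varpi$. We write $|N|$ for the total length. These are the modules of finite length over a hereditary order, and lattice sequences are projective modules over the same order. Every object of $\CC$ is a direct sum of uniserial ones, and a uniserial object is determined by its length and the degree of a generator. Thus $N$ is determined by the numbers $|(\tau^dN)_i|$.

For $a,b\in X$, put
\[
N(a,b):=a/(a\cap b)\in\CC,\qquad d(a,b):=|N(a,b)|.
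\]
Here $\tau$ is induced by the inclusions, and degrees $i$ and $i+m$ are identified by $\varpi$. By duality, $|N(b,a)_i|=|N(a,b)_{1-i}|$. In particular $d$ is symmetric and its balls are finite. If $m=2$ and $N=N(a,b)$, it also follows that the index of $b_i$ in $a_i$ is $|N_i|-|N_{1-i}|$. Since $t(a_0)=|a_1/a_2|$, we obtain
\begin{equation}\label{type}
t(b_0)-t(a_0)=2\,(|N_0|-|N_1|).
\end{equation}

\begin{lemma}\label{lem:between}
For $a,b,c\in X$ we have $d(a,b)\leq d(a,c)+d(c,b)$. The map
\[
c\longmapsto N':=(a\cap c)/(a\cap b)
\]
is a bijection from the set of $c\in X$ for which equality holds to the set of subobjects of $N(a,b)$. Moreover $N'\cong N(c,b)$ and $N(a,b)/N'\cong N(a,c)$.
\end{lemma}

\begin{proof}
We have
\[
d(a,b)\leq|a/(a\cap b\cap c)|=d(a,c)+|(a\cap c)/(a\cap b\cap c)|\leq d(a,c)+d(c,b).
\]
Equality holds throughout exactly when
\begin{equation}\label{between}
a\cap b\subset c\qquad\text{and}\qquad c=(a\cap c)+(b\cap c).
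\end{equation}
In that case the two isomorphisms are clear. Further, $e:=a\cap c$ satisfies $e^*=a+c=a+(b\cap c)$. Hence $e^*\cap b=b\cap c$, and $c=e+(e^*\cap b)$ is determined by $e$.

Conversely, let $e$ be a sequence with $a\cap b\subset e\subset a$, and put $c:=e+(e^*\cap b)$. Since $e\subset a\subset e^*$, the modular law gives $c^*=e^*\cap(e+b)=c$ and $a\cap c=e+(a\cap b)=e$. Thus $c\in X$ and \eqref{between} holds.
\end{proof}

\subsection{Orbits}
For $a\in Y$ and $b\in X$, denote by $\bar u$ the image of $u$ in $N(a,b)_0$. Let $U_{n,a}$ be the stabilizer of $a$ in $U_n$.

\begin{lemma}\label{lem:orbit}
Let $a\in Y$ and $b,b'\in X$. The pairs $(N(a,b),\bar u)$ and $(N(a,b'),\bar u)$ are isomorphic if and only if $b$ and $b'$ lie in the same $U_{n,a}$-orbit.
\end{lemma}

\begin{proof}
Only one direction needs proof, so let $\varphi:N(a,b')\to N(a,b)$ be an isomorphism of pairs. Apply Lemma \ref{lem:apt} to $(a,b)$, and write $V_{n+1}=V^+\oplus V^0\oplus V^-$, where $V^+$ is spanned by the $e_j$ and $V^-$ by the $f_j$. Then $a\subset b$ on $V^0\oplus V^-$. The map $a\cap V^+\to N(a,b)$ is a projective cover with kernel $b\cap V^+$. Define $V'^+$, $V'^0$, $V'^-$ in the same way for $(a,b')$.

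The map $\varphi$ lifts to an isomorphism $V'^+\to V^+$ carrying $a$ to $a$ and $b'$ to $b$. By self-duality, its contragredient $V'^-\to V^-$ has the same property. By Witt cancellation and the last assertion of Lemma \ref{lem:apt}, there is an isometry $V'^0\to V^0$ carrying $a$ to $a$. Together these maps give $g\in U_{n+1}$ such that
\[
ga=a,\qquad gb'=b,\qquad u':=gu\equiv u\pmod L,\qquad\text{where }L:=a_0\cap b_0.
\]
It remains to find $g'\in U_{n+1}$ that fixes $a$ and $b$ and sends $u$ to $u'$, for then $g'^{-1}g\in U_{n,a}$ sends $b'$ to $b$. This is an instance of Kneser's form of Witt's theorem \cite{Kn}, which we verify directly.

Write $u=u^++u^0+u^-$. Then $u^0,u^-\in L$, and
\[
1=\ip u{u^0}+\ip u{u^-}+\overline{\ip u{u^-}}.
\]
So $\ip uL=\o$, and likewise $\ip{u'}L=\o$. Since $L/\p L$ is not a union of two proper subspaces, there is $x_2\in L$ for which $\ip u{x_2}$ and $\ip{u'}{x_2}$ are both units. Put $x_1:=u-u'\in L$. If $\ip u{x_1}$ is a unit, let $B$ be the $1\times1$ matrix with this entry. Otherwise let
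\[
B:=\begin{pmatrix}\ip u{x_1}&-\ip{x_2}{u'}\\ \ip u{x_2}&\theta\ip{x_2}{x_2}\end{pmatrix}.
\]
In both cases $B$ is invertible over $\o$, and $B_{ij}+\overline{B_{ji}}=\ip{x_j}{x_i}$. This identity implies that
\[
g'(v):=v-\sum_{i,j}(B^{-1})_{ij}\ip v{x_j}\,x_i
\]
is an isometry. The first column of $B$ shows that $g'u=u-x_1=u'$. Finally, \eqref{ineq} gives $g'a\subset a$ and $g'b\subset b$, and these are equalities by self-duality.
\end{proof}

\section{The Hall bimodule}\label{sec:hall}

Let $\CH$ be the space of finitely supported complex functions on isomorphism classes of objects of $\CC$. Let $\CM$ be the analogous space for pairs $(N,v)$ with $v\in N_0$. For $\alpha,\beta\in\CH$ and $\mu\in\CM$, define
\begin{equation}\label{hall}
\begin{aligned}
(\alpha\beta)(N)&:=\sum_{N'\subset N}\alpha(N/N')\,\beta(N'),\\
(\alpha\mu)(N,v)&:=\sum_{v\in N'\subset N}\alpha(N/N')\,\mu(N',v),\\
(\mu\beta)(N,v)&:=\sum_{N'\subset N}\mu(N/N',\bar v)\,\beta(N').
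\end{aligned}
\end{equation}
Then $\CH$ is the Hall algebra of $\CC$ and $\CM$ is an $\CH$-bimodule. Both are graded by the dimension vector $(|N_i|)_i$. Let $[N]\in\CH$ be the characteristic function of $N$, and let $\iota\in\CM$ be that of the zero pair. Thus
\begin{equation}\label{aib}
(\alpha\iota\beta)(N,v)=\sum_{v\in N'\subset N}\alpha(N/N')\,\beta(N').
\end{equation}
Products of subspaces will denote linear spans. We put $\|N\|:=\sum_{d\geq0}|\tau^dN|$.

\subsection{Pairs}
The \emph{height} of a nonzero homogeneous $v\in N$ is the largest $h$ with $v\in\tau^hN$. Its \emph{order} is the least $o$ with $\tau^ov=0$. The following normal form is well known; compare \cite{AH,BB}.

\begin{lemma}\label{lem:pair}
Every pair is isomorphic to $\bigoplus_j(N^j,v^j)\oplus(N'',0)$, where each $N^j$ is uniserial, $v^j\neq0$, and the heights $h_j$ and the orders $o_j$ of the $v^j$ both increase strictly with $j$. The pair $(N,v)$ is determined by $N$ and the set $\{(h_j,o_j)\}$. It is also determined by $N$ and the set $\{(i,h):\tau^iv\in\tau^hN\}$.
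\end{lemma}

\begin{proof}
Decompose $N$ into uniserial summands. Suppose that two nonzero components of $v$ satisfy $h_j\leq h_k$ and $o_j\geq o_k$. Write $v^j=\tau^{h_j}g$ with $g$ a generator of $N^j$, and $v^k=\tau^{h_j}w$. Then $g\mapsto w$ defines a morphism $N^j\to N^k$, so an automorphism of $N$ removes $v^k$. Repeating this gives the normal form.

The numbers $(h_j,o_j)$ determine $(N^j,v^j)$, and then $N$ determines $N''$. They can be recovered from the heights of the nonzero $\tau^iv$, which are $i+\min\{h_j:o_j>i\}$.
\end{proof}

\begin{proposition}\label{prop:gen}
We have $\CM=\CH\iota\CH$.
\end{proposition}

\begin{proof}
Call $\gamma:\Z_{\geq0}\to\Z_{\geq0}$ \emph{admissible} if $\gamma(0)=0$ and both $\gamma$ and $\delta(d):=d-\gamma(d)$ are nondecreasing. Put
\[
\gamma N:=\sum_{d\geq0}\big(\tau^{\delta(d)}N\cap\ker\tau^{\gamma(d)}\big).
\]
This operation commutes with direct sums. On a uniserial object of length $d$ it gives the subobject of length $\gamma(d)$.

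For a pair in normal form, $\gamma_v(d):=\max(0,\max_j\min(o_j,d-h_j))$ is admissible, and its corners determine the $(h_j,o_j)$. Moreover $v\in\gamma N$ if and only if $\gamma_v\leq\gamma$. Let $\mu_{N,\gamma}$ be the characteristic function of the pairs $(N,v)$ with $v\in\gamma N$. By Lemma \ref{lem:pair}, $\mu_{N,\gamma_v}$ is the characteristic function of $(N,v)$ plus those of pairs $(N,v')$ with $\gamma_{v'}<\gamma_v$. So the $\mu_{N,\gamma}$ with $N$ fixed span the functions supported on $N$. By induction on $\|N\|$, it suffices to show that, with $A:=N/\gamma N$ and $B:=\gamma N$,
\begin{equation}\label{lead}
[A]\iota[B]=\mu_{N,\gamma}+\big(\text{a function supported on pairs $(E,v)$ with }\|E\|<\|N\|\big).
\end{equation}

Let $E$ have a subobject $B'\cong B$ with $E/B'\cong A$. Fix $d$ and put $T:=\tau^{\delta(d)}E$. The map $\tau^{\gamma(d)}$ induces a surjection
\[
\tau^{\delta(d)}A\cong T/(T\cap B')\longrightarrow\tau^dE/\tau^{\gamma(d)}(T\cap B').
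\]
Hence for each $i$,
\begin{equation}\label{horn}
|(\tau^dE)_i|\leq|(\tau^{\delta(d)}A)_{i+\gamma(d)}|+|(\tau^{\gamma(d)}B)_i|.
\end{equation}
Equality for all $i$ forces the surjection to be injective, and so $T\cap\ker\tau^{\gamma(d)}\subset B'$.

For $E=N$, equality holds in \eqref{horn}. Indeed, it is enough to compare total lengths on a uniserial summand of length $d'$, and writing $x^+=\max(x,0)$ we have
\[
(d'-d)^+=(\delta(d')-\delta(d))^++(\gamma(d')-\gamma(d))^+.
\]
It follows that $\|E\|\leq\|N\|$ in general. If $\|E\|=\|N\|$, then \eqref{horn} is an equality for all $d$ and $i$. In that case $E\cong N$ and $\gamma E\subset B'$, so $B'=\gamma E$ by lengths. This proves \eqref{lead}.
\end{proof}

\subsection{Change of the base ring}
Let $\CC^\flat$ be the category obtained from $\CC$ by replacing $\o$ with $\BF_q[[\varpi]]$. It consists of the nilpotent representations of a cyclic quiver over $\BF_q$. By Lemma \ref{lem:pair}, the objects and the pairs of $\CC$ and $\CC^\flat$ have the same parametrization. The next lemma extends the corresponding fact for the classical Hall algebra \cite[Chapter II]{Mac}.

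\begin{lemma}\label{lem:flat}
These bijections identify $(\CH,\CM)$ with the Hall algebra and the Hall bimodule of $\CC^\flat$.
\end{lemma}

\begin{proof}
The product $[N/\tau N][\tau N/\tau^2N]\cdots$ equals $[N]$ plus terms $[E]$ with $\|E\|<\|N\|$. Hence semisimple objects generate $\CH$. It is therefore enough to compare their left and right actions on $\CM$; the pairs with $v=0$ account for the product in $\CH$.

Fix $(N,v)$. Choose generators $g_j$ of uniserial summands of $N$ such that the nonzero components of $v$ are of the form $\tau^{h_j}g_j$. The elements $\tau^hg_j$ give bases of the $\BF_q$-spaces $\tau^hN/\tau^{h+1}N$ and $\ker\tau$. We use these bases to identify these spaces with their counterparts in $\CC^\flat$.

The left action involves subobjects $N'\supset\tau N$, which correspond to graded subspaces $T\subset N/\tau N$. The quotient $\tau^hN'/\tau^{h+1}N$ is the image $T_h$ of $T$ under the coordinate projection to $\tau^hN/\tau^{h+1}N$. We have $\tau^iv\in\tau^hN'$ exactly when $\tau^iv\in\tau^hN$ and its class, which is a sum of basis vectors, lies in $T_h$.

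The right action involves quotients $N/T$, where $T\subset\ker\tau$ is a graded subspace. The graded lengths of $\tau^h(N/T)$ are read off from the intersection of $T$ with the coordinate subspace $T^h:=\ker\tau\cap\tau^hN$. We have $\tau^iv\in\tau^hN+T$ exactly when the components of $\tau^iv$ outside $\tau^hN$ are basis vectors of $\ker\tau$ whose sum lies in $T+T^h$.

These conditions on $T$ are the same for $\CC$ and $\CC^\flat$. By Lemma \ref{lem:pair}, they determine the isomorphism classes that occur in \eqref{hall}.
\end{proof}

\section{The part of defect zero}\label{sec:zero}

Until \S\ref{sec:proofs} we take $m=2$. The \emph{defect} of $N$ is $|N_0|-|N_1|$. Let $\CH^j$ and $\CM^j$ be the subspaces of functions supported in defect $j$. By \eqref{type}, defect zero is the condition that preserves the type of a vertex lattice.

\begin{theorem}\label{thm:zero}
We have $\CM^0=\CH^0\iota\CH^0$.
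\end{theorem}

By Proposition \ref{prop:gen}, this amounts to
\begin{equation}\label{goal}
\CH^j\iota\CH^{-j}\subset\CH^0\iota\CH^0\qquad\text{for all }j\in\Z.
\end{equation}

\subsection{Reduction to the Kronecker quiver}
By Lemma \ref{lem:flat}, we may assume that the objects of $\CC$ are pairs of $\BF_q$-linear maps $x:N_1\to N_0$ and $y:N_0\to N_1$ with $xy$ nilpotent. A representation of the Kronecker quiver is instead a pair of maps $x,x':N_1\to N_0$. The formulas \eqref{hall} define a Hall algebra and a Hall bimodule for this quiver too.

We relate the two by Lusztig's Fourier transform \cite{Lu}. Fix a nontrivial character $\psi$ of $\BF_q$. For a function $\mu$ on Kronecker pairs, and for $xy$ nilpotent, put
\[
(\Phi\mu)(x,y,v):=\sum_{x'}\mu(x,x',v)\,\psi(\tr x'y).
\]
Define $\Phi$ on the Hall algebra in the same way. By Fourier inversion, $\Phi$ is surjective in each dimension vector. If $\alpha$ and $\beta$ have dimension vectors $(d''_0,d''_1)$ and $(d'_0,d'_1)$, then
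\[
\Phi(\alpha\iota\beta)=q^{d''_1d'_0}\,\Phi(\alpha)\,\iota\,\Phi(\beta).
\]
To see this, fix an $x$-stable graded subspace $N'$ containing $v$ in \eqref{aib}, and first sum over the block of $x'$ in $\Hom(N_1/N'_1,N'_0)$. The sum vanishes unless $y(N'_0)\subset N'_1$, and in that case it contributes the factor $q^{d''_1d'_0}$.

It therefore suffices to prove \eqref{goal} for the Kronecker quiver. Until \S\ref{sec:proofs}, the symbols $\CH$, $\CM$ and $\iota$ refer to that quiver.

\subsection{Relations}
We recall the classical description of Kronecker modules \cite[\S3.2]{Ri}. The indecomposables are $P_l$, of dimension $(l+1,l)$, and $I_l$, of dimension $(l,l+1)$, for $l\geq0$, together with modules of defect zero. Direct sums of the latter are called regular, and they are closed under extensions. For regular $R$ of dimension $(d,d)$,
\begin{gather*}
\Hom(R,P_l)=\Hom(I_k,P_l)=\Hom(I_k,R)=0,\qquad \Ext^1(P_l,R)=\Ext^1(R,I_k)=0,\\
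\dim\Hom(R,I_k)=d,\qquad\dim\Hom(I_l,I_k)=\max(l-k+1,0).
\end{gather*}
A nonzero map $P_0\to P_l$ is injective with regular cokernel. A nonzero map $I_l\to I_k$ is surjective with regular kernel.

Let $E_d\in\CH^0$ be the characteristic function of the regular modules of dimension $(d,d)$, so that $E_0=1$. Put
\[
p_l:=\iota[P_l]-[P_l]\iota.
\]
This is the characteristic function of the pairs $(P_l,v)$ with $v\neq0$.

\begin{lemma}\label{lem:rel}
We have
\begin{align}
[I_0]\iota&=\iota[I_0],\label{R0}\\
E_d\,p_0&=\sum_{l=0}^dp_l\,E_{d-l},\label{R1}\\
[I_k]E_d&=\sum_{i=0}^d\#\BP^i(\BF_q)\,q^{d-i}\,E_{d-i}[I_{k+i}].\label{R2}
\end{align}
\end{lemma}

Relation \eqref{R2} is a form of the Hecke relation in the Hall algebra of $\BP^1$; see \cite{BK}.

\begin{proof}
Relation \eqref{R0} holds because $I_0$ is zero in degree $0$.

Let $N$ have dimension $(d+1,d)$. The left side of \eqref{R1} is the characteristic function of the pairs $(N,v)$ with $v\neq0$ and $N/\BF_qv$ regular. The right side is that of the pairs $(P_l\oplus R,v)$ with $R$ regular and $v\notin R$. If $N/\BF_qv$ is regular, then no $I_k$ maps nontrivially to $N$. So $N\cong P_l\oplus R$, and $v\notin R$ since the quotient has no summand $P_l$. Conversely, if $v\notin R$, then $(P_l\oplus R)/\BF_qv$ is an extension of the regular module $P_l/\BF_q\bar v$ by $R$.

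The left side of \eqref{R2}, evaluated at $N$, counts surjections $N\to I_k$ with regular kernel, up to scalars. If one exists, then $N$ has no summand $P_l$, so $N\cong R\oplus I_l$ for some $l$. A map $R\oplus I_l\to I_k$ is a surjection with regular kernel exactly when it is nonzero on $I_l$. For $l=k+i$ there are $(q^{i+1}-1)q^{d-i}$ such maps. Finally, $E_{d-i}[I_{k+i}]$ is the characteristic function of the modules $R\oplus I_{k+i}$ of this dimension.
\end{proof}

Put $J:=\CH^0\iota\CH^0$, and let $\CN_D$ be the part of $\CH\iota\CH$ of dimension $(D,D)$. We write $\equiv$ for congruence modulo $J$. We shall prove $\CN_D\subset J$ by induction on $D$, the case $D=0$ being trivial. So fix $D\geq1$ and assume the inclusion for all smaller values. Since $J$ is an $\CH^0$-bimodule,
\begin{equation}\label{ind}
E_d\,\CN_{D-d}\subset J\quad\text{and}\quad\CN_{D-d}\,E_d\subset J\qquad(1\leq d\leq D).
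\end{equation}

\subsection{The products $[I_k]\iota[P_l]$}

\begin{lemma}\label{lem:IP}
If $k+l=D-1$, then $[I_k]\iota[P_l]\in J$.
\end{lemma}

\begin{proof}
Put $B_l:=[I_k]p_l$, where $k=D-1-l$. Then $B_l\equiv[I_k]\iota[P_l]$. Multiply \eqref{R1}, with $d=l$, on the left by $[I_k]$. By \eqref{ind}, the right side is congruent to $B_l$. By \eqref{R2} and \eqref{ind}, the left side is congruent to $\#\BP^l(\BF_q)[I_{D-1}]p_0$. Thus
\[
B_l\equiv\#\BP^l(\BF_q)\,B_0\qquad(0\leq l\leq D-1).
\]
On the other hand, \eqref{R0} gives $B_{D-1}\equiv\iota[I_0][P_{D-1}]\equiv0$. Hence $B_0\equiv0$, and so $B_l\equiv0$ for all $l$.
\end{proof}

\subsection{The products $[P_l]\iota[I_k]$}

\begin{lemma}\label{lem:PI}
If $k+l=D-1$, then $[P_l]\iota[I_k]\in J$.
\end{lemma}

\begin{proof}
Put $A_l:=p_l[I_k]$, where $k=D-1-l$, and put $A_{-1}:=0$. Then $A_l\equiv-[P_l]\iota[I_k]$. Let $E(z):=\sum E_dz^d$ and $p(z):=\sum p_lz^l$. Since $\sum_i\#\BP^i(\BF_q)z^i=(1-z)^{-1}(1-qz)^{-1}$, relation \eqref{R2} gives
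\[
E(qz)[I_k]=\big([I_k]-(1+q)z[I_{k+1}]+qz^2[I_{k+2}]\big)E(z).
\]
Relation \eqref{R1} reads $E(z)p_0=p(z)E(z)$. Combining the two, we get
\[
E(z)\,p_0[I_k]=p(z)\big([I_k]-(1+q^{-1})z[I_{k+1}]+q^{-1}z^2[I_{k+2}]\big)E(q^{-1}z).
\]
For $1\leq l\leq D-1$ and $k=D-1-l$, take the coefficient of $z^l$ and apply \eqref{ind}. This yields
\[
A_l-(1+q^{-1})A_{l-1}+q^{-1}A_{l-2}\equiv0.
\]
Therefore $A_l\equiv(1+q^{-1}+\cdots+q^{-l})A_0$. By \eqref{R0} we have $A_{D-1}\equiv-[P_{D-1}][I_0]\iota\equiv0$. Hence $A_l\equiv0$ for all $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Suppose that $N=N'\oplus N''$. Then $[N'][N'']$ is a positive multiple of $[N]$ plus terms $[E]$, where $E$ is a nonsplit extension of $N'$ by $N''$. For such $E$,
\[
\dim\End E\leq\dim\Hom(N,E)<\dim\End N.
\]
A module of positive defect has a summand $P_l$, and a module of negative defect has a summand $I_k$. By induction on $\dim\End N$, it follows that for $j\geq1$,
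\[
\CH^j=\sum_l\CH^{j-1}[P_l]=\sum_l[P_l]\CH^{j-1},\qquad
\CH^{-j}=\sum_k\CH^{1-j}[I_k]=\sum_k[I_k]\CH^{1-j}.
\]
By Lemmas \ref{lem:IP} and \ref{lem:PI} and the induction hypothesis, $[P_l]\iota[I_k]$ and $[I_k]\iota[P_l]$ lie in $J$ whenever $k+l+1\leq D$. Hence, in dimension $(D,D)$,
\[
\CH^j\iota\CH^{-j}\subset\CH^{j-1}\iota\CH^{1-j}\qquad\text{and}\qquad
\CH^{-j}\iota\CH^j\subset\CH^{1-j}\iota\CH^{j-1}.
\]
Iterating gives $\CN_D\subset J$. This completes the induction and proves \eqref{goal}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:chain}}\label{sec:proofs}
We return to the category $\CC$, with $m=2s$ arbitrary. Fix $a\in Y$. Let $\CF_a$ be the space of finitely supported $U_{n,a}$-invariant functions on $X$. For $\alpha,\beta\in\CH$, define $\alpha\star\beta\in\CF_a$ by
\[
(\alpha\star\beta)(b):=\sum_{c\in Y}\alpha(N(a,c))\,\beta(N(c,b)).
\]

\begin{proposition}\label{prop:span}
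The functions $\alpha\star\beta$ span $\CF_a$. If $m=2$, those with $\alpha,\beta\in\CH^0$ span the subspace of functions supported on $\{b:t(b_0)=t(a_0)\}$.
\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ be homogeneous, with lengths adding up to $D$. By Lemma \ref{lem:between}, $(\alpha\star\beta)(b)=0$ if $d(a,b)>D$. If $d(a,b)=D$, the contributing $c\in X$ correspond to subobjects $N'\subset N(a,b)$, and $c\in Y$ if and only if $\bar u\in N'$. Hence \eqref{aib} gives
\begin{equation}\label{top}
(\alpha\star\beta)(b)=(\alpha\iota\beta)(N(a,b),\bar u)\qquad\text{when }d(a,b)=D.
\end{equation}

Now take any $b$ and put $D:=d(a,b)$. By Proposition \ref{prop:gen}, the characteristic function of $(N(a,b),\bar u)$ is a sum $\sum_k\alpha_k\iota\beta_k$ of terms as above. By \eqref{top} and Lemma \ref{lem:orbit}, $\sum_k\alpha_k\star\beta_k$ is the characteristic function of the orbit $U_{n,a}b$ plus a function supported at distance less than $D$ from $a$. The first assertion follows by induction on $D$.

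If $m=2$ and $t(b_0)=t(a_0)$, then $N(a,b)$ has defect zero by \eqref{type}. Theorem \ref{thm:zero} allows us to take $\alpha_k,\beta_k\in\CH^0$. By \eqref{type} again, $\alpha_k\star\beta_k$ is then supported on sequences of the same type as $a$, so the same induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=2$, and let $a\in Y$ correspond to $\Lambda$. By Lemma \ref{lem:apt}, the sequences of the same type as $a$ in $Y$ and in $X$ are identified with $U_n/K_n$ and $U_{n+1}/K_{n+1}$. For $\alpha,\beta\in\CH^0$, put
\[
\phi(h):=\alpha(N(a,ha))\quad(h\in U_n),\qquad\phi'(g):=\beta(N(a,ga))\quad(g\in U_{n+1}).
\]
These functions lie in the two Hecke algebras. Giving $K_n$ volume one, we have
\[
(\alpha\star\beta)(ga)=\sum_{h\in U_n/K_n}\phi(h)\phi'(h^{-1}g)=(\phi*\phi')(g).
\]
So (a) follows from Proposition \ref{prop:span}.

For (b), suppose that $\ell$ vanishes on $\pi^K$. Choose nonzero vectors $w\in\pi_n^{K_n}$ and $v\in\pi_{n+1}^{K_{n+1}}$. With $\check\phi(h):=\phi(h^{-1})$, the invariance of $\ell$ gives
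\[
\ell\big(w\otimes\pi_{n+1}(\phi*\phi')v\big)=\ell\big(\pi_n(\check\phi)w\otimes\pi_{n+1}(\phi')v\big)=0
\]
for all $\phi$ and $\phi'$. Applying (a) to the characteristic function of $K_ngK_{n+1}$, we get $\ell(w\otimes gv)=0$ for all $g\in U_{n+1}$. The $H$-translates of the vectors $w\otimes gv$ span $\pi$, so $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Take $m=2s$. Choose $a\in Y$ and $b^0\in X$ whose stabilizers in $U_n$ and $U_{n+1}$ fix nonzero vectors $w\in\pi_n$ and $v\in\pi_{n+1}$ respectively. Put $v_b:=gv$ if $b=gb^0$, and $v_b:=0$ if $b\notin U_{n+1}b^0$. Suppose that $\ell$ vanishes on $\pi^{K(\Lambda_\bullet)}$ for every chain of $s$ vertex lattices in $V_n$.

For $c\in Y$ and $\beta\in\CH$, the vector $v'_c:=\sum_b\beta(N(c,b))v_b$ is fixed by the stabilizer of $c$ in $U_{n+1}$. Averaging $w$ over $U_{n,c}$ shows that $\ell(w\otimes v'_c)=0$. Consequently
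\[
\sum_{b\in X}(\alpha\star\beta)(b)\,\ell(w\otimes v_b)=0\qquad(\alpha,\beta\in\CH).
\]
The function $b\mapsto\ell(w\otimes v_b)$ is $U_{n,a}$-invariant, so it vanishes by Proposition \ref{prop:span}. As before, this forces $\ell=0$, a contradiction.

For the last assertion, recall that the Iwahori subgroups of an unramified unitary group are the stabilizers of maximal chains. Every chain in $V_n$ is contained in a maximal one, and all maximal chains are conjugate under $U_n$.
\end{proof}

\section{Local relative characters}\label{sec:char}

In this section we work under the hypotheses of Corollary \ref{cor}. For a compact open subgroup $K\subset G$, let $e_K$ be its Haar probability measure. Up to a nonzero normalizing factor, the relative character of \cite[\S3.4]{DZ} is
\[
J_\pi(f)=\int_H\operatorname{Tr}\big(\pi(h)\pi(f)\big)\,dh.
\]
In \cite{DZ} and \cite[\S5]{LZ}, the norm $\ip uu$ is arbitrary, and a vertex parahoric subgroup has type $(t,t+\epsilon)$, where $\epsilon\in\{0,1\}$ has the parity of $\val\ip uu$. After dividing the form by $\ip uu$, such a subgroup is $K(\Lambda)$ with $t(\Lambda)=t$ if $\epsilon=0$, and with $t(\Lambda)=n-t$ if $\epsilon=1$.

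\begin{proof}[Proof of Corollary \ref{cor}\textup{(a)}]
The form $(v,v')\mapsto\int_H(\pi(h)v,v')\,dh$ on the tempered representation $\pi$ converges absolutely. By a theorem of Beuzart-Plessis \cite{BP16}, it is nonzero when $\Hom_H(\pi,\C)\neq0$. By multiplicity one \cite{AGRS}, it equals $C\,\ell(v)\overline{\ell(v')}$ with $C\neq0$ and $\ell\neq0$. Thus
\[
J_\pi(e_K)=C\sum_v|\ell(v)|^2,
\]
where $v$ runs over an orthonormal basis of $\pi^K$. Now apply Theorem \ref{thm:main}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}\textup{(b)}]
By (a), it suffices to find $\Lambda$ of type $1$ or $n-1$ with $\pi^{K(\Lambda)}\neq0$. We use the local Langlands correspondence for unitary groups \cite{Mok,KMSW}, and write $\phi_r$ for the parameter of $\pi_r$.

We first recall the structure of a unitary unramified principal series of $U_r$ \cite{Ke}. It is irreducible if $r$ is odd, and it has length at most two in general. When it is reducible, its constituents are induced from the two constituents of a principal series of a unitary group of rank one. These two are spherical for the two classes of maximal compact subgroups. Adding hyperbolic planes with lattices of type $0$ or $2$ and inducing the fixed vectors, we obtain the following.
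\begin{itemize}
\item[$(*)$] Each constituent has nonzero fixed vectors for vertex lattices of all types that occur in $V_r$, with at most one exception. The exception can only be the smallest or the largest type, and there is none if $r$ is odd.
\end{itemize}
Since $\phi_{n+1}$ is unramified and tempered, $U_{n+1}$ is quasi-split and $(*)$ applies to $\pi_{n+1}$.

By \cite[Lemma 3.6.1]{DZ}, we have $n\geq2$ and $\phi_n=(\St_2\otimes\xi)\oplus\phi'$, with $\xi$ and $\phi'$ unramified. Since $\phi_n$ is conjugate self-dual of sign $(-1)^{n-1}$, we have $\xi(\varpi)=(-1)^n$. The refined Gan--Gross--Prasad conjecture, proved in \cite{BP15}, describes the character of the component group attached to $\pi_n$. Its value on a summand $\rho\subset\phi_n$ is the root number $\varepsilon(\rho\otimes\phi_{n+1})$. For an additive character that is trivial on $F_0$ and has conductor $\o$, this root number is $1$ for unramified $\rho$, while
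\[
\varepsilon(\St_2\otimes\xi\otimes\phi_{n+1})=(-\xi(\varpi))^{n+1}\det\phi_{n+1}(\mathrm{Frob})=(-1)^{n+1}.
\]

Suppose that $n$ is even. Then $\varepsilon(\phi_n\otimes\phi_{n+1})=-1$, so $V_n$ is not split and its types are $1,3,\ldots,n-1$. The parameter $\St_2$ corresponds to the trivial representation of the anisotropic unitary group in two variables. Hence $\pi_n$ is a constituent of a unitary unramified principal series. By $(*)$, it has a fixed vector for type $1$ or for type $n-1$, while $\pi_{n+1}$ has fixed vectors for all types.

Suppose that $n$ is odd. Then $V_{n+1}$ is split, and the types in $V_n$ and $V_{n+1}$ are the even numbers up to $n-1$ and $n+1$ respectively. All the root numbers above equal $1$, so $\pi_n$ is generic. By \cite[Theorem 1.1]{AOY}, a generic tempered representation of conductor one has a nonzero vector fixed by the newform subgroup of level $\p$. That subgroup and the center of $U_n$ generate the stabilizer of a lattice of type $n-1$, and the center acts trivially on $\pi_n$. Since $0<n-1<n+1$, $(*)$ shows that $\pi_{n+1}$ also has a fixed vector for type $n-1$.
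\end{proof}

\begin{remark}
Our results assert nonvanishing only, and they give no formula for $J_\pi(e_K)$. For orthogonal and ramified unitary groups, they concern the full isometry groups and the full stabilizers of lattices. For chains that are neither single lattices nor maximal, Theorem \ref{thm:chain} produces some test level of the given length, and we have not shown that a prescribed chain works. We also leave aside whether Corollary \ref{cor}(b) suffices to relax the hypothesis at inert places in \cite[Theorem C]{DZ}.
\end{remark}

\end{document}
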